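\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\VV{\mathbb V}
\def\KK{\mathbb K}
\def\sH{\mathscr H}
\def\sL{\mathscr L}
\def\sI{\mathscr I}
\def\sK{\mathscr K}
\def\sN{\mathscr N}
\def\sM{\mathscr M}
\def\sO{\mathscr O}
\def\sV{\mathscr V}
\def\Mb{\overline M}
\def\ev{\mathrm{ev}}
\def\pt{\mathrm{pt}}
\def\cy{\mathrm{cy}}
\def\one{\mathbf 1}

\title[The conifold gap for Calabi--Yau summands]{The conifold gap for Calabi--Yau summands of cohomological field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The conifold gap conjecture predicts that, in suitable flat coordinates, the genus $g$ potential of a Calabi--Yau threefold has a single polar term, with a Bernoulli coefficient.Chang--Guo--You--Zhang proved it for the quintic and other one-parameter Fermat models, using Mixed-Spin-P fields.

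This paper derives the gap from the axioms of a cohomological field theory.
We prove it for every Calabi--Yau summand of a holomorphic conformal family of such theories, along every conifold divisor where the summand meets one simple eigenvalue transversally.
The number of parameters and the rest of the theory are arbitrary.
We then show that the Gromov--Witten theory of a Calabi--Yau threefold is such a summand, in all genera, whenever the threefold is the center of a Fano blowup and has the same second cohomology as the ambient variety.
These threefolds need not be complete intersections or zero loci of vector bundles.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The higher genus Gromov--Witten potentials $F_g$ of a Calabi--Yau threefold are expected to obey two kinds of constraints.
The Feynman rule of Bershadsky--Cecotti--Ooguri--Vafa (BCOV) \cite{BCOV} determines $F_g$ from lower genera, up to a rational function on the K\"ahler moduli space.
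The conifold gap \cite{GV,HKQ} then prescribes the poles of this function.

Both are known for the quintic.
Chang--Guo--Li proved the Feynman rule \cite{CGL1,CGL2}, and Chang--Guo--You--Zhang recently proved the gap \cite{CGYZ}, also for the Fermat hypersurfaces of degrees $6$, $8$ and $10$.
Both proofs use Mixed-Spin-P (MSP) fields.
In order to reach more threefolds, Chang--Guo--Li--Li--Zhou introduced $\Omega$-stability \cite{CGLLZ}.
It produces many generalizations of MSP theory, and they asked which of these lead to the predicted structures.
They announce the Feynman rule for complete intersections in products of projective spaces.
For non-compact targets, the gap was proved by Brini for local $\PP^2$ \cite{Bri}, and by Chen--Chen--Fang--Zong for toric mirror curves \cite{CCFZ}.

\medskip
We first recall how the quintic is treated, and then describe our results.
The precise statements are in the next section.

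The part of MSP theory used in \cite{CGYZ} is a cohomological field theory (CohFT) that is polynomial in the Novikov variable $q$.
Localization splits it into the theory of the quintic and the theory of a point.
The splitting is singular at $q=5^{-5}$, although the whole theory is not.
So the poles of the two pieces must cancel.
The abstract gap theorem \cite[Theorem~1]{CGYZ} turns this into a transfer principle.
It assumes that there is one parameter, that the complement of the threefold is a single point, that the quantum differential equations satisfy several regularity conditions, and that the theory of the point already has a gap.
These assumptions are then checked in each model.

For a general threefold this is not available.
The complement is a large theory, which need not be semisimple, and there may be no explicit $I$-function to compute with.

Our first result, Theorem~\ref{thm:gap}, removes the need for such computations.
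We show that, at a simple conifold divisor, every flat section of the Calabi--Yau summand that is invariant under the local monodromy is \emph{holomorphic} as a section of the whole theory.
The derivative of $F_g$ along such a section is then a correlator of the whole theory, so it has no pole.
These sections give all directions except that of the vanishing period $t$.
The polar part of $F_g$ therefore depends on $t$ alone, and homogeneity leaves only $t^{2-2g}$.
A computation in rank one gives the coefficient.
Apart from holomorphicity and the dimension constraint of a Calabi--Yau threefold, every hypothesis concerns genus zero.

Our second result, Theorem~\ref{thm:blowup}, supplies the whole theory geometrically.
If the blowup $Y$ of a variety along the threefold $X$ is Fano, then the ordinary Gromov--Witten theory of $Y$ can take the place of MSP theory.
Together, the two results give the Feynman rule and the gap for $X$.

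We do not prove the conjecture for all Calabi--Yau threefolds.
We also do not treat divisors where several eigenvalues meet the summand at once, or prove that a conifold divisor always exists.

\medskip
Several ingredients come from earlier work.
We use Givental's formalism \cite{Giv1,Giv2} in the intrinsic form of Coates--Iritani \cite{CI}.
The vanishing of graphs in Lemma~\ref{lem:additive} and the integral in Section~\ref{sec:coefficient} generalize the $R$-matrix factorization and the Laplace transform of \cite{CGYZ}.
The genus zero part of Proposition~\ref{prop:split} is known (see \cite{HYZZ}), and our proof in higher genus is modeled on the contractibility of the Ran space \cite{BD}.
The genus zero decomposition of the quantum cohomology of a blowup is due to Iritani \cite{Iri}, whose master space we use.

\section{A brief outline of the results}\label{sec:outline}

All CohFTs are $\mathbb Z/2$-graded and have a flat unit $\one$.
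We omit Koszul signs.
We write $\eta$ for the pairing and $\star$ for the quantum product.

We begin with a language for CohFTs up to the action of $R$-matrices.
Let $\sH_+$ be a free $k[[z]]$-module of finite rank, where $k$ is a $\CC$-algebra.
Suppose it has a perfect pairing with $(x,zy)=z(x,y)=-(zx,y)$.
A \emph{frame} is a $k$-submodule $W$ with $\sH_+=W[[z]]$, on which the pairing is independent of $z$.
Its \emph{polarization} is $z^{-1}W[z^{-1}]$.
A \emph{theory} consists of $\sH_+$, an even vector $v\in\sH_+$ called the vacuum, and $k$-multilinear correlators $C^W_{g,n}$ on $\sH_+$ for each frame $W$ and each $2g-2+n>0$.
We require that $C^W_{g,n}$ kills $z^{3g-2+n}\sH_+$.
We also require that $C^{W'}_{g,n}$ is the sum over stable graphs with vertices $C^W$ and with propagator
\begin{equation}\label{eq:propagator}
\frac{\eta_W^{-1}-\eta_{W'}^{-1}}{z_1+z_2}\in\sH_+\widehat\otimes_k\sH_+,
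\end{equation}
where $\eta_W^{-1}\in W\otimes W$ is the inverse of the pairing.

A CohFT $\Omega$ on $H$ defines a theory $\Theta(\Omega)$, with $\sH_+=H[[z]]$, $v=\one$ and
\[
C^H_{g,n}(a_1z^{k_1},\ldots,a_nz^{k_n})=\int_{\Mb_{g,n}}\Omega_{g,n}(a_1,\ldots,a_n)\prod\psi_i^{k_i}.
\]
Translating by $z(\one-v)$ gives a theory $\Theta(\Omega,v)$ with vacuum $v$.
Here a scalar factor $a$ in $v$ acts on $C_{g,n}$ by $a^{2-2g-n}$, as the dilaton equation dictates.
The unit-preserving action of an $R$-matrix \cite{PPZ} then reads $\Theta(R.\Omega)\cong\Theta(\Omega,R^{-1}\one)$.

A \emph{family} over a complex manifold $\sM$ of dimension $h$ is a holomorphic family of CohFTs on $H$, together with a closed $H^{\ev}$-valued form $d\tau$, such that
\[
d\Omega_{g,n}=\pi_*\Omega_{g,n+1}(\ldots,d\tau).
\]
Its quantum connection is $\nabla=d-z^{-1}d\tau\star$.
We call the family \emph{conformal} if its genus zero part has an Euler field, so that the big quantum connection extends in the $z$ direction.
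The Gromov--Witten classes of a Fano manifold are Laurent polynomials in the Novikov variables, and they form a conformal family.
A series in $z$ is called holomorphic, or meromorphic, if each of its coefficients is.

We will see in Proposition~\ref{prop:split} that every factor of the algebra $(H,\star)$ determines a direct summand of $\Theta(\Omega)$.
Consider a factor defined over the field of meromorphic functions on $\sM$.
Let $\sH_+^{\cy}$ be the corresponding summand and $v_{\cy}$ its vacuum.
We add a scalar form times $z^{-1}$ to $\nabla$, so that $z\nabla$ is traceless on $\sH_+^{\cy,\ev}/z$.
Let
\[
\sL\subset\sH_+^{\cy,\ev}[z^{-1}]
\]
be the span, over power series in $z$, of $v_{\cy}$ and all its covariant derivatives.
We say that elements of $z^d\sL$ have \emph{degree} at least $d$.
We say that odd elements of $z^d\sH^{\cy}_+$ have degree at least $d+\frac32$.

A frame of $\sH_+^{\cy}$ is \emph{adapted} if it has a grading
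\[
W=W^0\oplus W^1\oplus W^{3/2}\oplus W^2\oplus W^3
\]
with the following properties.
The odd part is $W^{3/2}$, and the other pieces have ranks $1,h,h,1$.
The piece $W^d$ pairs only with $W^{3-d}$.
Finally, $\sL=\bigoplus_{d=0}^3z^{-d}W^d[[z]]$, the sum being over integers.

\begin{defi}\label{def:cy}
The summand is \emph{Calabi--Yau} if it has an adapted frame $W$ such that
\begin{enumerate}
\item $v_{\cy}$ and its first derivatives span $W^0\oplus z^{-1}W^1$ modulo $z\sL$;
\item $C^W_{g,n}(x_1,\ldots,x_n)=0$ whenever $\sum_i(\deg x_i-1)>0$.
\end{enumerate}
\end{defi}

In this case $\sV=\sL/z\sL$ is a flat bundle of rank $2h+2$, with the symplectic form $z^3(\ ,\ )$.
It has a Hodge filtration, where $F^{3-d}$ is the image of $\sL\cap z^{-d}\sH_+^{\cy}$.
Let $\VV$ be its space of local flat sections, and let $\bar v$ be the image of $v_{\cy}$.
The multiples of $\bar v$ sweep out a Lagrangian cone in $\VV$, with tangent spaces $F^2$.

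A \emph{flag} $U$ consists of a line $U_0$ in a Lagrangian $U_1\subset\sV$.
An adapted frame determines a flag opposite to $F^\bullet$, namely $U_0=z^{-3}W^3$ and $U_1=U_0\oplus z^{-2}W^2$.
For a flat opposite flag $U$ and $g\ge2$, we define a function on the cone by
\begin{equation}\label{eq:potential}
F_g^U(a\bar v)=a^{2-2g}\,C^W_{g,0},
\end{equation}
where $W$ is any adapted frame with flag $U$ (Lemma~\ref{lem:frames}).
The cone is locally the graph of a differential over $\VV/U_1$.
We let $F_0^U$ be its generating function, with the sign chosen so that its third derivative along $\sM$ is $C_{0,3}((-z\nabla v_{\cy})^{\otimes3})$.

\medskip
We now fix a general point of a prime divisor $(\Delta=0)\subset\sM$.

\begin{defi}\label{def:conifold}
The divisor is a \emph{simple conifold divisor} if both of the following hold near this point.
\begin{enumerate}
\item The quantum algebra has a holomorphic factor which, for $\Delta\ne0$, is the product of the Calabi--Yau factor and a factor of rank one.
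The eigenvalues of $d\tau\star$ on these two factors differ by $du$, where $u=\Delta^2\cdot(\text{unit})$.
\item The local monodromy of $\VV$ is not the identity.
\end{enumerate}
\end{defi}

For a Fano manifold, $u$ is the difference of the eigenvalues of $c_1\star$.
We will see that the monodromy invariants form a hyperplane $K=\delta^\perp\subset\VV$, and that $\bar v$ pairs holomorphically with $K$.
We call $t=\langle\bar v,\delta\rangle$ the vanishing period.

Let $U$ be a flat flag with $U_1\subset K$.
Choose a basis $\gamma_0,\ldots,\gamma_h$ of $U_1$ with $\gamma_0\in U_0$ and $\gamma_1=\delta$, and set $\omega_I=\langle\bar v,\gamma_I\rangle$.
Following \cite{CGYZ}, we call $U$ \emph{admissible} if $t=\omega_1$ vanishes on the divisor, $\omega_0\ne0$, and $\omega_1/\omega_0,\ldots,\omega_h/\omega_0$ are local coordinates at our point.
Then $\omega_0,\ldots,\omega_h$ are coordinates on the cone.

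\begin{theo}\label{thm:gap}
Consider a Calabi--Yau summand of a conformal family, a simple conifold divisor, and an admissible flag $U$.
Then there is a constant $n\ne0$ such that
\begin{align*}
F_0^U&=\frac n2\,t^2\log t+\text{holomorphic},\\
F_g^U&=n^{1-g}\,\frac{B_{2g}}{2g(2g-2)}\,t^{2-2g}+\text{holomorphic}\qquad(g\ge2).
\end{align*}
\end{theo}

We now turn to geometry.
Let $X$ be a smooth projective threefold with $K_X=0$ and $H^1(X,\CC)=0$.
Suppose that $X$ lies in a smooth projective variety $B$, with codimension $c\ge2$, and that
\begin{equation}\label{eq:host}
Y=\mathrm{Bl}_XB\ \text{ is Fano},\qquad H^2(B,\mathbb Q)\overset{\cong}{\longrightarrow}H^2(X,\mathbb Q).
\end{equation}
Let $D_1,\ldots,D_h$ be nef divisors forming a basis of $H^2(B,\mathbb Q)$, and let $-\sigma$ be the exceptional divisor.
We weight a curve $C\subset Y$ by $q^{\sigma\cdot C}\prod Q_i^{D_i\cdot C}$, and we set $q=-1$.
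The Gromov--Witten classes of $Y$ are then polynomials in $Q\in\CC^h$.

At $Q=0$, the operator $\sigma\star$ has the eigenvalue $1$ (Lemma~\ref{lem:fiber}).
The corresponding idempotent extends to an algebraic function of $Q$.
Let $\sM$ be the smooth locus of the normalization of $(\CC^*)^h$ in its field of definition.

\begin{theo}\label{thm:blowup}
Assume \eqref{eq:host}.
Then this idempotent defines a Calabi--Yau summand over $\sM$.
Near $Q=0$, the bundle $\sV$ is $H^{\ev}(X)$ with its small quantum connection at $\sum T_iD_i$, where $T_i=\log Q_i+O(Q)$.
Moreover $\bar v=I(Q)\cdot\one$ with $I(0)\ne0$.
For the flag $U=(H^6(X)\subset H^{\ge4}(X))$ and all $g\ge2$, we have
\[
F^U_g(\bar v)=I^{2-2g}\,F^X_g(T),
\]
where $F_g^X$ is the Gromov--Witten potential of $X$.
\end{theo}

\begin{coro}\label{cor:main}
Assume \eqref{eq:host}.
Then $I^{2-2g}F_g^X$ is a sum over stable graphs whose vertices are rational functions on $\sM$, and whose propagator is a polynomial in the affine coordinates of the flag $U$.
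Substituting an admissible flag at any simple conifold divisor gives a function with the gap of Theorem~\ref{thm:gap}.
\end{coro}

\begin{proof}
Choose an adapted frame that is rational on $\sM$.
Its correlators are rational.
An adapted frame for any other opposite flag is obtained from it by a unipotent graded isometry, which is polynomial in that flag.
Now apply \eqref{eq:propagator} and the two theorems.
\end{proof}

The first assertion of the corollary is the Feynman rule, in the A-model form of \cite{CGL2}.

\section{Summands of a CohFT}

\subsection{Splitting along idempotents}

\begin{prop}\label{prop:split}
Let $\Omega$ be a family, and let $H=H_1\times H_2$ be a holomorphic decomposition of its quantum algebra.
Then $\Theta(\Omega)$ is canonically a direct sum of two holomorphic theories, with $\sH^i_+/z=H_i$.
They have the following properties.
\begin{enumerate}
\item Each $\sH_+^i[z^{-1}]$ is preserved by $\nabla$, including the $z$ direction if $\Omega$ is conformal.
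It is meromorphic along any divisor where $H_i$ is.
\item Fix a frame of $\sH^i_+$ at a point $b$.
On the formal neighborhood of $b$, the $i$-th summand is $\Theta(\Omega^i,v_i)$, where $\Omega^i$ is a family whose standard frame at $b$ is the given one.
\end{enumerate}
\end{prop}

\begin{proof}
We work on the formal space of all shifts of $\Omega_b$.
Choose $a\in H^{\ev}$ whose eigenvalues on $H_1$ and $H_2$ are disjoint.
There is a unique idempotent endomorphism $\Pi$ of $\sH_+$ that lifts the projection to $H_1$ and commutes with $\nabla_a$.
It is found order by order in $z$, by inverting $\operatorname{ad}(a\star)$ on off-diagonal matrices.
This recursion shows that $\Pi$ is holomorphic, or meromorphic, in $b$.
By uniqueness, $\Pi$ is self-adjoint.

The commutator of $\Pi$ with any other component of the connection is off-diagonal and commutes with $\nabla_a$.
Its leading coefficient in $z$ commutes with $a\star$, so the commutator is zero.
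This proves (1).

Choose frames of the two summands at $b$, and let $\Omega'=R.\Omega_b$ be the CohFT that belongs to their sum.
By \cite{Giv2}, the shifts of $\Omega'$ give the same $\sH_+$ and $\nabla$, with frames whose polarizations are parallel.
Since $\Pi$ is flat, it preserves these frames.
Hence $\Pi$ is a constant matrix in them, and it commutes with the big quantum product.
So the genus zero potential of $\Omega'$ splits.
It determines the genus zero classes \cite{KM1}, so these split too.
The proposition now follows from the next lemma.
\end{proof}

\begin{lemm}
Let $\Omega$ be a CohFT on an orthogonal sum $H_1\oplus H_2$.
Call a class \emph{mixed} if it has insertions from both summands.
If the mixed classes vanish in genus zero, then they vanish in all genera.
\end{lemm}

\begin{proof}
We use induction on $g$.
Write $\one=\one_1+\one_2$.
Take $a_1\in H_1$ and $a_2\in H_2$, and set
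\[
\alpha_m=\Omega_{g,n+m}(a_1,\ldots,a_n,\one_1^{\otimes m}).
\]
Let $D_{ij}$ be the sum of the boundary divisors on which the markings $i$ and $j$ lie on a rational tail.
These classes are compatible with pullback under forgetting other markings.
Put $\xi_j=D_{1,n+j}-D_{2,n+j}$.

Let $\pi$ forget the last marking.
By the genus zero hypothesis, $\alpha_m$ vanishes on each component of $D_{2,n+m}$.
The class $\pi^*\alpha_{m-1}-\alpha_m$ has last insertion $\one_2$, so it vanishes on each component of $D_{1,n+m}$.
Hence $\pi_*(\alpha_m\xi_m)=\alpha_{m-1}$.
It follows that $\alpha_0$ is the pushforward of $\alpha_m\xi_1\cdots\xi_m$.

Let $\mathscr C\to M_{g,1}$ be the universal smooth curve.
On the locus of curves with rational tails, $\xi_j$ is pulled back from the fiber power $\mathscr C^{m+1}$, which records the marking $2$ and the last $m$ markings.
There it restricts to zero on the fibers of the first projection $\mathscr C^{m+1}\to\mathscr C$.
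So $\xi_1\cdots\xi_m$ lies in the $m$-th step of the Leray filtration, which is zero for $m>2\dim\mathscr C$.

For such $m$, the class $\xi_1\cdots\xi_m$ is therefore a sum of pushforwards from the remaining boundary divisors \cite[8.2.8]{Del}.
The restriction of $\alpha_m$ to each of them is a sum of terms with a mixed factor of lower genus.
Thus $\alpha_m\xi_1\cdots\xi_m=0$, and so $\alpha_0=0$.
\end{proof}

\subsection{The potentials of a Calabi--Yau summand}

\begin{lemm}\label{lem:frames}
Every opposite flag comes from an adapted frame defined over the same field.
Condition (2) of Definition~\ref{def:cy} holds in every adapted frame.
The correlators with $\sum(\deg x_i-1)=0$ depend only on the flag.
\end{lemm}

\begin{proof}
An opposite flag splits the Hodge filtration.
Lift this splitting to a basis of $\sH_+^{\cy}$.
Its Gram matrix is constant and graded up to a factor $1+(\text{positive degree})$.
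Multiplying the basis by the inverse square root of this factor gives an adapted frame.

For an adapted frame, $\eta_W^{-1}$ has degree $3$, and its leading term depends only on the flag.
So \eqref{eq:propagator} has degree at least $2$, and it has degree at least $3$ if the flags agree.
The last two assertions follow by summing $\deg-1$ over all half-edges and legs of a graph.
\end{proof}

\begin{lemm}\label{lem:derivative}
Let $W$ be an adapted frame with flat flag $U$.
Let $x\in\sH_+^{\cy,\ev}$ have degree at least $1$, and let $\bar x\in F^2$ be the class of $z^{-1}x$.
Then $C^W_{g,1}(x)=-\partial_{\bar x}F^U_g$ for $g\ge2$.
\end{lemm}

\begin{proof}
Apply Proposition~\ref{prop:split}(2) to $W$ at a point.
The polarization of $\Omega^i$ is parallel and $\nabla$ preserves $\sL$.
So its frame stays adapted, with flag $U$.
Writing $v=v_{\cy}$, the string, dilaton and shift equations for $\Theta(\Omega^i,v)$ are
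\[
C_{g,1}(v)=0,\qquad C_{g,1}(zv)=(2g-2)C_{g,0},\qquad C_{g,1}(z\nabla v)=-dC_{g,0}.
\]
The first shows that our normalization of $\nabla$ does not affect the third.
The last two prove the lemma, because $zv$ and $z\nabla v$ span the possible $x$ modulo degree $2$.
\end{proof}

\section{Examples}

\subsection{Threefolds with a Fano blowup}
Let $X$ be the Calabi--Yau zero locus of a transverse section of an ample rank two bundle $E$ on a fivefold $B$.
By Sommese's Lefschetz theorem, $H^2(B)=H^2(X)$, and so $\det E=-K_B$.
Then $-K_Y$ is the restriction of the ample tautological class of $\PP(E)$, and \eqref{eq:host} holds.
This covers all general Calabi--Yau complete intersections of at least two very ample divisors in a smooth projective variety.

Condition \eqref{eq:host} also holds for any $X\subset\PP^6$ of Picard number one that is cut out by cubics.
Indeed, if $D$ is the hyperplane class, then $-K_Y=2(3D+\sigma)+D$ is ample.
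This covers the Pfaffian threefolds of degrees $13$ and $14$.

\subsection{Simple conifold divisors}
Let $B$ be a product of projective spaces, of dimension five, and let $E=L_1\oplus L_2$.
Then $Y$ is a hypersurface of class $\xi=-K_Y$ in a toric variety.
By the mirror theorem \cite{Giv0}, after a scalar shift the quantum multiplications by divisors satisfy the symbols of the hypergeometric equations.
One of these is
\[
(\xi-L_1)(\xi-L_2)=q\xi.
\]
The ring $H^{\ev}(Y)$ is generated by divisors.
In both cases below, the solutions for general $Q$ are the origin and $\chi(B)$ reduced points.
The Calabi--Yau factor lies at the origin.
By counting ranks, each of the other points occurs exactly once.
Thus $u=\xi$.

First let $B=\PP^5$, $L_1=aD$ and $L_2=bD$, with $a+b=6$.
The other relation is $D^6=Q(\xi-aD)^a(\xi-bD)^b$.
In terms of $y=\xi/D$, we get
\[
Q=(y-a)^{-a}(y-b)^{-b},\qquad u=\frac{qy^2}{(y-a)(y-b)}.
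\]
At $y=0$ we have $d\log Q/dy=2$.
So condition (1) of Definition~\ref{def:conifold} holds at $Q=a^{-a}b^{-b}$, the familiar conifold value.
For the quintic, the Yukawa coupling gives $n=-5$ in the normalization of \cite{CGYZ}, and our formula agrees with theirs.

Next let $B=(\PP^1)^5$ and $L_1=L_2=\sum D_j$, so that $h=5$.
The other relations are $D_j^2=Q_j(\xi-L_1)^2$.
The $32$ eigenvalues are
\[
u=q\Big(1+\sum_j\pm\sqrt{Q_j}\Big)^2.
\]
So condition (1) holds at a general point of their zero locus.

\section{Proof of the gap theorem}

We work on a small polydisc about the chosen point, with ring of functions $\sO$.
By Proposition~\ref{prop:split}, the holomorphic factor in Definition~\ref{def:conifold} defines a holomorphic theory.
We denote its module by $\sH_+$ and its vacuum by $v$.
For $\Delta\ne0$ we have
\[
\sH_+=\sH_+^{\cy}\oplus\sH_+^{\pt},
\]
where the second summand has rank one.
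On it, $z\nabla$ equals $-du$ modulo $z$.

\subsection{Invariant flat sections are holomorphic}
The connection on $\sL$ has no pole in $z$.
Its multivalued flat sections therefore form a free $\CC[[z]]$-module $\sL^\nabla$ of rank $r=2h+2$, with $\sL^\nabla/z=\VV$.
Let $\sK\subset\sL^\nabla$ be the submodule of monodromy invariants.

\begin{lemm}\label{lem:regular}
The module $\sK$ has rank $r-1$.
Its elements are holomorphic sections of $z^{-3}\sH_+$.
\end{lemm}

\begin{proof}
Restrict to a disc transverse to the divisor, and complete at $\Delta=0$.
We consider only even parts.
Let $\sN$ consist of the elements of $z^{-3}\sH_+$ that lie in $\sL\oplus\sH_+^{\pt}$ over $\CC((\Delta))$.
It is a finite $\CC[[\Delta,z]]$-module, and $z^{-3}\sH_+/\sN$ has no $\Delta$-torsion.
Hence $\sN$ has depth two, and it is free.

The operator $z\nabla_\Delta$ preserves $\sN$.
Modulo $z$, it is linear of rank one, with trace $-u'$.
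Choose a basis $n_0,\ldots,n_r$ of $\sN$ such that $n_1,\ldots,n_r$ span its kernel modulo $z$.
For $x=\sum_{i\ge1}a_in_i+zbn_0$, we have $\nabla_\Delta x\in\sN$.
Modulo $z$, this operator has the form
\begin{equation}\label{eq:fredholm}
(a,b)\longmapsto(a'+Aa+\alpha b,\ \beta a-u'b),
\end{equation}
where $A$, $\alpha$ and $\beta$ are matrices over $\CC[[\Delta]]$.

The function $u'$ has a simple zero.
So for large $k$, the map \eqref{eq:fredholm} takes pairs that vanish to orders $(k+1,k)$ bijectively to pairs that vanish to orders $(k,k+1)$.
Its kernel and cokernel are thus finite dimensional, and its index is
\[
\big(r(k+1)+k\big)-\big(rk+k+1\big)=r-1.
\]
A block that is invertible modulo $z$ is invertible.
After eliminating such a block, $\nabla_\Delta$ becomes a map $\CC[[z]]^{m+r-1}\to\CC[[z]]^m$ for some $m$.
Hence $\sN$ contains at least $r-1$ independent flat sections.
Their components in $\sH^{\pt}_+$ vanish, because $u'\ne0$.

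Eliminating $b$ from \eqref{eq:fredholm} gives the connection on $\sV$, with at most a simple pole.
So each $\sL/z^k$ is regular singular, and these formal solutions converge.
They therefore lie in $\sK$.
On the other hand, $\sK$ has rank at most $r-1$ by Definition~\ref{def:conifold}(2).
Thus every element of $\sK$ is holomorphic on each transverse disc, and hence on the polydisc.
\end{proof}

Since $\sK$ is saturated, $K=\sK/z$ is a hyperplane in $\VV$, and it is the space of invariants.

\begin{lemm}\label{lem:isotropic}
The basis $\gamma_0,\ldots,\gamma_h$ lifts to elements $\tilde\gamma_I\in\sK$ with $(\tilde\gamma_I,\tilde\gamma_J)=0$.
\end{lemm}

\begin{proof}
Let $\tilde\delta$ generate $\sK^\perp$.
The monodromy is an isometry that fixes $\sK$.
So it has the form $x\mapsto x+a\,(\tilde\delta,x)\tilde\delta$, with $a\in\CC((z))$ nonzero.
It commutes with the connection in the $z$ direction, so its determinant is independent of $z$.
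Modulo $z$ it is symplectic, so this determinant is $1$.
Hence $(\tilde\delta,\tilde\delta)=0$.
The form $z^3(\ ,\ )$ is then perfect on $\sK/\tilde\delta$, and the Lagrangian $U_1/\delta$ lifts order by order in $z$.
\end{proof}

\subsection{A holomorphic frame}
Put $\tilde\omega_I=z^3(v,\tilde\gamma_I)\in\sO[[z]]$, which equals $\omega_I$ modulo $z$.
Define
\[
\phi^0=\frac{z^3\tilde\gamma_0}{\tilde\omega_0},\qquad
\phi^i=z^2\Big(\tilde\gamma_i-\frac{\tilde\omega_i}{\tilde\omega_0}\tilde\gamma_0\Big),\quad 1\le i\le h.
\]
For $\Delta\ne0$ we have $z^3\sL\subset\sH_+^{\cy}$.
An element of $z^2\sL$ lies in $\sH_+^{\cy}$ if it is orthogonal to $v$.
So the $\phi^I$ have no pole in $z$.
By Lemma~\ref{lem:regular}, they are holomorphic sections of $\sH_+$.

We have $(v,\phi^0)=1$, $(v,\phi^i)=0$ and
\[
(z\nabla v,\phi^i)\equiv-\omega_0\,d(\omega_i/\omega_0)\pmod z.
\]
By admissibility, the $\phi^I$ pair perfectly with $v$ and the $h$ components of $z\nabla v$.
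Hence they span an isotropic direct summand $\sI\subset\sH_+$.
All elements of $\sI$ have degree at least $2$.

In the even part, $\sI^\perp/\sI$ has rank one.
Choose a holomorphic $e\in\sI^\perp$ with $(e,e)=1$.
Choose holomorphic vectors $f_I$, dual to the $\phi^I$, that are orthogonal to $e$ and span an isotropic submodule.
Together with the $\phi^I$ and a holomorphic frame of the odd part, they span a holomorphic frame $W$.

For $\Delta\ne0$ we define a second frame $W_0$.
Let $e_{\pt}$ be the projection of $e$ to $\sH^{\pt}_+$.
Choose $\phi_I\in\sH_+^{\cy}$, dual to the $\phi^I$, that span an isotropic submodule.
Let $W_0$ be spanned by $e_{\pt}$, the $\phi^I$, the $\phi_I$ and the same odd frame.
For $i\ge1$, the vector $\phi_i$ is orthogonal to $\phi^0$, so it has degree at least $1$.
Thus the Calabi--Yau part of $W_0$ is adapted, and its flag is $U$.
We write $C^{\cy}$ and $C^{\pt}$ for the correlators of the two summands in $W_0$.

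\begin{lemm}\label{lem:additive}
Let $x_1,\ldots,x_m\in\sH_+$ be holomorphic, with Calabi--Yau components of degree at least $1$.
Then $C^{\cy}_{g,m}(x)+C^{\pt}_{g,m}(x)$ is holomorphic.
\end{lemm}

\begin{proof}
We have $e-e_{\pt}\in\sI$ and $f_I-\phi_I\in\sI^\perp=\sI\oplus\sH_+^{\pt}$.
So the propagator from $W_0$ to $W$ lies in $\sI\otimes\sI^\perp+\sI^\perp\otimes\sI$.
In the graph sum for $C^W_{g,m}(x)$, every term with an edge therefore has a Calabi--Yau vertex with an insertion in $\sI$.
The other insertions at this vertex have degree at least $1$.
The term vanishes by Definition~\ref{def:cy}(2).
Hence the sum in question equals $C^W_{g,m}(x)$, which is holomorphic.
\end{proof}

\subsection{The gap}
Let $\gamma\in K$, with a lift $\tilde\gamma\in\sK$.
By admissibility, there are unique $c^I\in\sO[[z]]$ such that
\[
x=z\Big(\tilde\gamma-\sum c^I\tilde\gamma_I\Big)
\]
is orthogonal to $v$ and to $\nabla v$.
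This section is holomorphic and has degree at least $1$.
In particular its pairing with $\sI$ has no pole in $z$.
Since $v_{\cy}$, $z\nabla v_{\cy}$ and $\sI$ span $\sH_+^{\cy,\ev}$, it follows that $x\in\sH^{\cy}_+$.

The section $x$ has no component in $\sH_+^{\pt}$.
So $\partial_{\bar x}F_g^U$ is holomorphic, by Lemmas~\ref{lem:derivative} and~\ref{lem:additive}.
Moreover, $\partial_{\bar x}\omega_I=\langle\gamma,\gamma_I\rangle$.
As $\gamma$ ranges over $K=\delta^\perp$, we obtain
\begin{equation}\label{eq:partials}
\frac{\partial F_g^U}{\partial\omega_I}\ \text{ is holomorphic for every } I\ne1.
\end{equation}

The flag $U$ is monodromy invariant, so $F_g^U$ has a Laurent expansion in $t=\omega_1$.
By \eqref{eq:partials}, the coefficients of the negative powers are constants.
Since $F_g^U$ is homogeneous of degree $2-2g$, we conclude that
\begin{equation}\label{eq:shape}
F_g^U=c_g\,t^{2-2g}+\text{holomorphic},\qquad c_g\in\CC.
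\end{equation}

In genus zero, we apply Lemma~\ref{lem:additive} to $x$ and two insertions taken from $zv$ and $z\nabla v$.
It shows that all third derivatives of $F_0^U$ are holomorphic, except possibly $\partial_t^3F_0^U$.
By homogeneity, the polar part of the latter is $n/t$ for a constant $n$.
If $n$ were zero, then $F_0^U$ would be holomorphic.
The flat coordinates of $\bar v$ would then be single valued, and the monodromy would be trivial.
So $n\ne0$, and the first formula of Theorem~\ref{thm:gap} follows.

\subsection{The coefficient}\label{sec:coefficient}
By Lemma~\ref{lem:additive}, $F_g^U+C^{\pt}_{g,0}$ is holomorphic.
By \eqref{eq:shape}, it remains to find the leading term of $C^{\pt}_{g,0}$.

We first normalize $e$.
The connection on $\sI^\perp/\sI$ has the form $-z^{-1}du+\theta$, where $\theta$ is closed, holomorphic and odd in $z$.
Multiplying $e$ by $\exp(-\int\theta)$, we may assume that $\nabla e_{\pt}=-z^{-1}du\,e_{\pt}$.

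By Teleman's theorem \cite{Tel}, a CohFT of rank one is an $R$-matrix transform of its topological part.
Apply this to the CohFT of Proposition~\ref{prop:split}(2) at one point off the divisor.
On the formal neighborhood of that point, the resulting frame has a parallel polarization.
So its unit generator is $\rho(z)e_{\pt}$, for a constant series $\rho$.
We replace $e$ by $\rho e$.
Write the vacuum of $\sH_+^{\pt}$ as $\nu(z)e_{\pt}$, with
\[
\nu(z)=\nu_0\exp\Big(-\sum_{k\ge1}s_kz^k\Big).
\]
The usual formula for a translation of the trivial CohFT gives
\begin{equation}\label{eq:point}
C^{\pt}_{g,0}=\nu_0^{2-2g}\int_{\Mb_g}\exp\Big(\sum s_k\kappa_k\Big),\qquad
C^{\pt}_{0,3}\big((-z\nabla_\Delta v)^{\otimes3}\big)=(u')^3\nu_0^2.
\end{equation}
By analytic continuation, this holds on the whole punctured polydisc.

We now compute $\nu$ on a transverse disc, where $u'=\mu\Delta+O(\Delta^2)$ and $\mu\ne0$.
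Write $e=e_{\pt}+z\sum a^I\tilde\gamma_I$, and let $P=\partial_\Delta+u'/z$.
Then
\[
z\nabla_\Delta e+u'e=z^2\sum\xi^I\tilde\gamma_I,\qquad\xi^I=Pa^I.
\]
The left side is a holomorphic section of $\sI$.
Hence $\xi^I\in\sO[[z]]$.
Pairing with $v$ gives $\sum\tilde\omega_I\xi^I\in z\sO[[z]]$.
We also have
\begin{equation}\label{eq:nu}
\nu(-z)=(v,e_{\pt})=(v,e)-z^{-2}\sum\tilde\omega_I\,P^{-1}\xi^I.
\end{equation}

Give $\Delta$ weight $1$ and $z$ weight $2$.
The operator $P^{-1}$ raises weights by at least $1$.
Its leading part is $P_0^{-1}$, where $P_0=\partial_\Delta+\mu\Delta/z$.
Let $\ell$ be the value of $\sum\omega_I'\xi^I$ at $\Delta=z=0$.
Then $\sum\omega_I(0)\xi^I=-\ell\Delta$, up to terms of weight at least $2$.
So, up to terms of weight at least $3$, the sum in \eqref{eq:nu} equals $\ell(\Delta P_0^{-1}1-P_0^{-1}\Delta)$.
One checks directly that
\[
P_0^{-1}\Delta=\frac z\mu,\qquad
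P_0^{-1}1=\sum_{j\ge0}(2j-1)!!\,\frac{z^{j+1}}{\mu^{j+1}\Delta^{2j+1}}.
\]
Therefore, up to terms of weight at least $-1$,
\begin{equation}\label{eq:leading}
\nu(z)=-\frac{\ell}{\mu^2\Delta^2}\sum_{k\ge0}(-1)^k(2k+1)!!\Big(\frac z{\mu\Delta^2}\Big)^k.
\end{equation}

Write $t=t_1\Delta+O(\Delta^2)$.
The Calabi--Yau three-point function of $-z\nabla_\Delta v$ has polar part $nt_1^2/\Delta$.
By \eqref{eq:point} and \eqref{eq:leading}, that of the point has polar part $\ell^2/(\mu\Delta)$.
They cancel by Lemma~\ref{lem:additive}.
Hence
\begin{equation}\label{eq:n}
nt_1^2=-\ell^2/\mu,
\end{equation}
and in particular $\ell\ne0$.

We use the following evaluation \cite{KN}, which is equivalent to the formula for the free energies of the Bessel curve \cite{IKT}.
If $\exp(-\sum s_kz^k)=\sum(-1)^k(2k+1)!!\,z^k$, then
\[
\int_{\Mb_g}\exp\Big(\sum s_k\kappa_k\Big)=(-1)^g\frac{B_{2g}}{2g(2g-2)}.
\]
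For $g=2$, this reads $\frac{105}{1152}-\frac{45\cdot29}{5760}+\frac{27\cdot7}{6\cdot240}=-\frac1{240}$.
Since $\dim\Mb_g=3g-3$, equations \eqref{eq:point} and \eqref{eq:leading} give
\[
C^{\pt}_{g,0}=(-1)^g\frac{B_{2g}}{2g(2g-2)}\Big(\frac\mu{\ell^2}\Big)^{g-1}\Delta^{2-2g}\big(1+O(\Delta)\big).
\]
By \eqref{eq:n}, we get $c_g=n^{1-g}B_{2g}/(2g(2g-2))$.
This proves Theorem~\ref{thm:gap}.

\section{The case of a Fano blowup}

We prove Theorem~\ref{thm:blowup} with a master space whose fixed loci are $X$ and $Y$.
The summand belonging to $X$ will turn out to be Galois conjugate to a summand belonging to $Y$.
Let $N$ be the normal bundle of $X$ in $B$.
Note that $H^{\ev}(X)$ is generated by the $D_i$, by hard Lefschetz.

\subsection{Curves in the exceptional fibers}
Consider the blowup of any smooth center $Z$ of codimension $r\ge2$, possibly equivariantly.
Let $f(y)=\sum c_i(N_Z)y^{r-i}$.
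Let $\star$ be the quantum product that counts only curves in the exceptional fibers.

\begin{lemm}\label{lem:fiber}
The generalized eigenspaces of $\sigma\star$ with nonzero eigenvalue are copies of $H^*(Z)$, one for each invertible root $\hat\sigma\in H^*(Z)$ of $f(y)+qy$.
On such a copy, $\sigma\star$ is multiplication by $\hat\sigma$, and divisors from the base act by cup product.
\end{lemm}

\begin{proof}
Let $\iota$ be the inclusion of the exceptional divisor, and let $p$ be its projection to $Z$.
Two-pointed rational curves of degree $d$ in a fiber have virtual dimension $(r-1)(d+1)$ over $Z$.
Only $d=1$ survives the pushforward to $\PP^{r-1}\times\PP^{r-1}$.
Hence
\[
\sigma\star x=\sigma x+q\,\iota_*p^*p_*\iota^*x.
\]
Represent classes on the exceptional divisor by polynomials in $\sigma$ of degree less than $r$.
Then $\iota^*$ takes $\sigma\star$ to multiplication by $y$ on $H^*(Z)[y]/(f(y)+qy)$.
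The operator $\sigma\star$ kills the kernel of $\iota^*$.
Also $\iota^*\iota_*p^*a=-ya$, so $\iota^*$ surjects onto each factor on which $y$ is invertible.
Finally, divisors from the base have degree zero on the fibers.
\end{proof}

\subsection{The master space}
Let $M$ be the blowup of $B\times\mathbb A^1$ along $X\times0$.
Let $\CC^*$ act on $\mathbb A^1$ with weight $\lambda$.
We now write $\sigma$ and $q$ for the exceptional class and the Novikov variable of $M$, and $q_Y$ for the Novikov variable of $Y$.

There are two fixed components.
The first is $Y$, whose normal bundle has first Chern class $\sigma+\lambda$.
The second is a copy of $X$ in $\PP(N\oplus\sO)$.
On it $\sigma=-\lambda$, and its normal bundle is $N\oplus\sO$, with weights $-\lambda$ and $\lambda$.

The spaces of stable maps to $M$ are proper over $\mathbb A^1$.
So the equivariant Gromov--Witten classes have at most simple poles in $\lambda$.
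By a dimension count, each coefficient of $Q^\beta$ is then a Laurent polynomial in $q$ and $\lambda$.
Thus the theory $\Theta(M)$ is defined over $\CC(q,\lambda)[[Q]]$.

By Lemma~\ref{lem:fiber}, the nonzero eigenvalues of $\sigma\star$ at $Q=0$ are the roots of
\begin{equation}\label{eq:roots}
y^{c-1}(y+\lambda)+q=0.
\end{equation}
Each root defines a summand of $\Theta(M)$.
Its projector is determined by $\nabla_{q\partial_q}$, through the recursion in Proposition~\ref{prop:split}.
So it is defined over the field generated by that root over $\CC(q,\lambda)$.

Set $\epsilon=1/\lambda$ and $q=-\lambda s^{c-1}$.
Let $\KK$ be an algebraic closure of $\CC(s)((\epsilon))$, and let
\[
A=\CC[s^{\pm1/2}][[\epsilon]]\subset\KK.
\]
We will use the two roots $\sigma_0=-\lambda(1+O(\epsilon))$ and $\sigma_1=s(1+O(\epsilon))$.
A homogeneous Novikov series of $M$ with coefficients in $\CC[\lambda^{\pm1}]$ defines an element of $\KK[[Q]]$.
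Indeed, for fixed $\beta$ the power of $q$ is bounded below, and the power of $\epsilon$ grows with it.

\begin{lemm}\label{lem:localization}
Over $\KK[[Q]]$, there is an isomorphism $\Theta(M)\cong\Theta_X\oplus\Theta_Y$ that respects the connections in $Q$ and $q$.
Here $\Theta_F=\Theta(\Omega^{F,\mathrm{tw}}_{\tau_F},v_F)$ is a shift and a translation of the theory of $F$ twisted by the inverse Euler class of its normal bundle.
We have $\tau_Y=O(\epsilon)$ and $v_Y=\one+O(\epsilon)$.
\end{lemm}

\begin{proof}
The first part is Givental's localization argument \cite{Giv1}.
It is carried out for fixed loci of positive dimension in \cite{CGT,CGL1}.
We recall the steps, to see that it applies here.

A fixed stable map consists of vertices that map to $F=X\sqcup Y$, and of edges that cover lines from $X$ to $\PP(N)\subset Y$.
All edges meeting a given fixed component have weights of the same sign there.
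So the virtual localization formula \cite{GP} is a graph sum with twisted descendant classes of $F$ at the vertices.
An edge moves in a gerbe over $\PP(N)$.
Pushing forward along its two evaluation maps, it contributes a tensor in $H^*(X)\otimes H^*(Y)$, with a power series in $\psi$ at each end.
No other property of the edges is used.

Group the graphs by their stabilizations.
The unmarked genus zero trees attached to a vertex sum to an insertion $\mathbf t(\psi)$.
The chains leading to a marking sum to an operator $L(\psi)$, and the chains joining two vertices sum to a tensor.
Now apply the ancestor--descendant formula \cite{KM2,Giv1}.
It turns descendants in the background $\mathbf t$ into the correlators of $\Theta_F$, and it replaces each insertion $x$ by $[S^Fx]_+$.
Here $S$ denotes the fundamental solution, and $(\tau_F,v_F)$ is defined by $[S^F_{\tau_F}(\mathbf t-z)]_+=-zv_F$.

The same localization applies to the genus zero two-point functions of $M$.
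With one descendant insertion, it shows that the leg term $[S^FL]_+$ equals $S^F(S^M)^{-1}$, expanded at $z=0$.
This is a flat isometry.
With two descendant insertions, it shows that the edge term is the propagator \eqref{eq:propagator} of this isometry.

It remains to estimate $\mathbf t$ on $Y$.
It is homogeneous of degree one, where $Q^\beta q^m$ has degree $c_1(B)\cdot\beta+cm$.
Every tree is attached along $\PP(N)$, so each term contains a cohomology class of positive degree.
Hence the term of class $(\beta,m)$ is divisible by $\epsilon^{w}$, where
\[
w=c_1(B)\cdot\beta+(c-1)m.
\]
On curves in $Y$, the number $w$ is the anticanonical degree, which is positive.
It is also positive on edges.
On curves in $X$, it equals $c_1(B)\cdot\beta$.
Since $-K_Y$ is ample on $\PP(N)$, the $\mathbb Q$-twist of $N^\vee$ by $c_1(B)/(c-1)$ is ample.
Its determinant is $c_1(B)|_X/(c-1)$, because $c_1(N)=c_1(B)|_X$.
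So $w>0$ on curves in $X$ as well.
Thus $\mathbf t=O(\epsilon)$ on $Y$.
\end{proof}

From now on, we multiply all pairings by $\lambda$, and all genus $g$ correlators by $\lambda^{1-g}$.
In class $(\beta,m)$, the twisting class of $Y$ is $\lambda^{g-1-m}(1+O(\epsilon))$.
So $\Theta_Y$ is now defined over $A[[Q]]$.
Modulo $\epsilon$, it is the Gromov--Witten theory of $Y$ with $q_Y=q/\lambda=-s^{c-1}$.

\begin{lemm}\label{lem:Xside}
The summand for $\sigma_0$ is isomorphic to $\Theta(\Omega^X_\tau,v)$ for some $\tau\in H^{\ge2}(X)$ and some $v$.
The isomorphism respects the connections in $Q$, up to a scalar form.
The curve class $d$ has weight $\sigma_0^{-c_1(N)\cdot d}Q^d$, and the $H^2$ part of $\tau$ vanishes at $Q=0$.
\end{lemm}

\begin{proof}
This summand is $\Theta_X$.
By quantum Riemann--Roch \cite{CG}, it is a shift and a translation of the untwisted theory, with $Q^d$ replaced by $(-\lambda)^{-c_1(N)\cdot d}Q^d$.
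The $H^0$ part of the shift only adds a scalar form to $\nabla$.
The $H^2$ part can be absorbed in the Novikov variables, by the divisor equation.
So it suffices to compute this part at $Q=0$.
Call it $\tau^{(2)}$, and note that it vanishes at $q=0$.

By flatness in $q$ and Lemma~\ref{lem:fiber}, $q\partial_q\tau^{(2)}$ is the $H^2$ part $\hat\sigma^{(2)}$ of the root $\hat\sigma$.
Expanding $f(\hat\sigma)+q\hat\sigma=0$ to first order, and differentiating \eqref{eq:roots}, we get
\[
\Big(\frac{c-1}{\sigma_0}+\frac1{\sigma_0+\lambda}\Big)\hat\sigma^{(2)}=-\frac{c_1(N)}{\sigma_0},\qquad
\frac{dq}q=\Big(\frac{c-1}{\sigma_0}+\frac1{\sigma_0+\lambda}\Big)d\sigma_0.
\]
Hence $\tau^{(2)}=-c_1(N)\log(-\sigma_0/\lambda)$, which gives the stated weight.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:blowup}}
The polynomial \eqref{eq:roots} is linear in $q$, so it is irreducible over $\CC(q,\lambda)$.
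Hence some automorphism of $\KK$ over $\CC(q,\lambda)$ takes $\sigma_0$ to $\sigma_1$.
It fixes $\Theta(M)$ and commutes with the derivatives in $Q$.
We apply it to Lemma~\ref{lem:Xside}.
For the summand $\Theta_1$ belonging to $\sigma_1$, this gives an isomorphism
\[
\Psi:\Theta_1\longrightarrow\Theta(\Omega^X_\tau,v)
\]
over $\KK[[Q]]$, with new $\tau$ and $v$, and with Novikov weights $\sigma_1^{-c_1(N)\cdot d}Q^d$.
On the other hand, $\Theta_1$ is a summand of $\Theta_Y$, so it is defined over $A[[Q]]$.
At $\epsilon=0$ and $s=1$, it is the summand in the theorem.
We need to justify this specialization.

Give $z$ degree $1$ and $H^k(X)$ degree $k/2$.
Let $I\cdot\one$ be the degree zero part of $v$.
Let $T$ be the point of $H^2(X)$ given by the Novikov weights and by $\tau$.
The spaces $\Mb_{g,n}(X,d)$ have virtual dimension $n$.
So, in the frame given by $\Psi$:
\begin{enumerate}
\item[(a)] on the even part, $\nabla$ is the small quantum connection $\nabla^X$ at $T$, up to terms of positive degree;
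\item[(b)] the correlators with $\sum(\deg x_i-1)>0$ vanish;
\item[(c)] $C_{g,0}=I^{2-2g}F_g^X(T)$.
\end{enumerate}
As in Lemma~\ref{lem:frames}, these properties survive any change of frame of the form $1+(\text{positive degree})$, and any change of the odd frame.
It suffices to find such a change after which the frame is defined over $A[[Q]]$.

Choose monomials $D^\alpha$ that form a basis of $H^{\ev}(X)$.
Let $x_\alpha$ be the result of applying $(z\nabla)^\alpha$ to the vacuum of $\Theta_1$, using the derivations $Q_i\partial_{Q_i}$.
By Lemma~\ref{lem:fiber} for $Y$, the $x_\alpha$ form a basis of the even part over $A[[Q]][[z]]$.
By (a), $\Psi(x_\alpha)$ has degree $|\alpha|$, and its leading term is
\[
y_\alpha=(z\nabla^X)^\alpha(I\cdot\one).
\]
So the $z^{-|\alpha|}x_\alpha$ form a basis of $\sL$.
In this basis, the connection on $\sV$ is defined over $A[[Q]]$, and it has nilpotent residues.

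The Frobenius method gives a fundamental solution over $A[[Q]][\log Q]$.
The normalized period of $\bar v$ without logarithms is $I/I(0)$.
The normalized periods with one logarithm are $(I/I(0))(\log Q_i+\tau_i)$, where $\sum\tau_iD_i$ is the $H^2$ part of $\tau$.
Hence $I/I(0)$ and the $\tau_i$ lie in $A[[Q]]$.
The pairing is perfect on the $x_\alpha$, so $I(0)^2$ is a unit of $\CC[s^{\pm1}][[\epsilon]]$.
Thus $I(0)$ is a unit of $A$.
The root $\sigma_1$ is also a unit of $A$.
Therefore the $y_\alpha$ form a basis of $H^{\ev}(X)\otimes A[[Q]][[z]]$.

Define $\Psi'$ by $\Psi'(x_\alpha)=y_\alpha$.
Then $(\Psi'\Psi'^*)^{-1/2}\Psi'$ is an isometry over $A[[Q]]$, and it differs from $\Psi$ by a factor $1+(\text{positive degree})$.
Together with any odd frame over $A[[Q]]$, it gives the required frame.

We may now set $\epsilon=0$ and $s=1$, so that $\sigma_1=1$.
Then (a), (b) and (c) hold for the summand of $Y$ over $\CC[[Q]]$.
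The $x_\alpha$ are rational on $\sM$.
By Lemma~\ref{lem:frames}, there is therefore a rational adapted frame, and it satisfies Definition~\ref{def:cy}.
Finally, $I$, $T$ and the flag $U$ are determined by the flat sections of a holomorphic connection with logarithmic poles.
So they converge near $Q=0$, and (c) is an identity of holomorphic functions.
This proves Theorem~\ref{thm:blowup}.

\begin{thebibliography}{CGLLZ}
\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, \emph{Chiral algebras}, Amer. Math. Soc., 2004.
\bibitem[BCOV]{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri and C.~Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).
\bibitem[Bri]{Bri} A.~Brini, \emph{Conifold gap and all-genus mirror symmetry for local $\PP^2$}, preprint, 2025.
\bibitem[CGL1]{CGL1} H.-L.~Chang, S.~Guo and J.~Li, \emph{Polynomial structure of Gromov--Witten potential of quintic 3-folds}, Ann. of Math. 194 (2021).
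\bibitem[CGL2]{CGL2} H.-L.~Chang, S.~Guo and J.~Li, \emph{BCOV's Feynman rule of quintic 3-folds}, arXiv:1810.00394.
\bibitem[CGLLZ]{CGLLZ} H.-L.~Chang, S.~Guo, J.~Li, W.-P.~Li and Y.~Zhou, \emph{Stability conditions in the mathematical Gauged Linear Sigma Model}, preprint, 2023.
\bibitem[CGYZ]{CGYZ} H.-L.~Chang, S.~Guo, L.~You and H.~Zhang, \emph{Conifold gap for the quintic threefold}, arXiv:2609.13921.
\bibitem[CCFZ]{CCFZ} J.~Chen, L.~Chen, B.~Fang and Z.~Zong, \emph{Conifold gap theorem for topological recursion}, arXiv:2608.11960.
\bibitem[CG]{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem[CGT]{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, \emph{Virasoro constraints for toric bundles}, Forum Math. Pi 12 (2024).
\bibitem[CI]{CI} T.~Coates and H.~Iritani, \emph{A Fock sheaf for Givental quantization}, Kyoto J. Math. 58 (2018).
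\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES 44 (1974).
\bibitem[GV]{GV} D.~Ghoshal and C.~Vafa, \emph{$c=1$ string as the topological theory of the conifold}, Nuclear Phys. B 453 (1995).
\bibitem[Giv0]{Giv0} A.~Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. 160, Birkh\"auser, 1998.
\bibitem[Giv1]{Giv1} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).
\bibitem[Giv2]{Giv2} A.~Givental, \emph{Symplectic geometry of Frobenius structures}, in Frobenius manifolds, Vieweg, 2004.
\bibitem[GP]{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem[HYZZ]{HYZZ} T.~Hinault, T.~Y.~Yu, C.~Zhang and S.~Zhang, \emph{Decomposition and framing of F-bundles and applications to quantum cohomology}, preprint, 2024.
\bibitem[HKQ]{HKQ} M.-x.~Huang, A.~Klemm and S.~Quackenbush, \emph{Topological string theory on compact Calabi--Yau: modularity and boundary conditions}, Lecture Notes in Phys. 757, Springer, 2009.
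\bibitem[Iri]{Iri} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem[IKT]{IKT} K.~Iwaki, T.~Koike and Y.~Takei, \emph{Voros coefficients for the hypergeometric differential equations and Eynard--Orantin's topological recursion, Part II}, J. Integrable Syst. 4 (2019).
\bibitem[KN]{KN} M.~Kazarian and P.~Norbury, \emph{Polynomial relations among kappa classes on the moduli space of curves}, Int. Math. Res. Not. (2024).
\bibitem[KM1]{KM1} M.~Kontsevich and Yu.~Manin, \emph{Quantum cohomology of a product}, Invent. Math. 124 (1996).
\bibitem[KM2]{KM2} M.~Kontsevich and Yu.~Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).
\bibitem[PPZ]{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\Mb_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Tel]{Tel} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).
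\end{thebibliography}
\end{document}
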